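\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Temperedness of percolation in higher rank]{Percolation in higher rank is tempered up to the uniqueness threshold}
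\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Bernoulli percolation on Bruhat--Tits buildings and products of trees of dimension at least two. We show that the joint spectrum of the Hecke algebra on the space of clusters is tempered unless there is a unique infinite cluster. It follows that the uniqueness threshold $p_u$ equals the $L^2$ threshold $p_{2\to2}$. For irreducible buildings we find the exact exponential decay rate of the two-point function at $p_u$. On Cayley graphs of irreducible higher rank lattices we prove non-uniqueness at $p_u$ and the corresponding upper bound for typical pairs of vertices.
\end{abstract}

\subjclass[2020]{60K35, 20E42, 22E40, 43A90}
\maketitle

\section{Introduction}
Let $G=G_1\times\dots\times G_m$, where each factor is either the group of rational points of a simply connected, almost simple, isotropic group over a non-archimedean local field, or the group of type preserving automorphisms of a locally finite biregular tree with degrees at least $3$. Let $X$ be the product of the associated buildings, $r$ its dimension, and $K$ the stabilizer of a special vertex $o$. We write $\mu_+\colon G\to\fa_+\subseteq\fa\simeq\R^r$ for the Cartan projection and $W$ for the Weyl group. The half sum of positive roots $\rho$ is normalized by $\vol(KgK)\asymp e^{2\rho(\mu_+(g))}$.

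Let $\cX$ be a connected locally finite graph on which $G$ acts with compact open stabilizers and finitely many orbits, and fix a vertex $x_0$. The basic example is the $1$-skeleton of $X$. In Bernoulli percolation each edge of $\cX$ is open with probability $p\in(0,1)$, independently of the others. Let $\tau_p(x,y)$ be the probability that $x$ and $y$ lie in the same open cluster, and let $T_p$ be the matrix with these entries. We are interested in the thresholds
\begin{align*}
p_u&\coloneqq\inf\{p\colon\text{almost surely there is a unique infinite cluster}\},\\
p_{2\to2}&\coloneqq\sup\{p\colon T_p\text{ is bounded on }\ell^2(\cX)\}.
\end{align*}
The first was studied systematically by Benjamini and Schramm \cite{BS96}, who asked what happens at $p_u$. The second was introduced by Hutchcroft \cite{Hut19}. One always has $p_{2\to2}\le p_u$, and on our graphs infinite clusters appear strictly before $p_{2\to2}$ \cite{Hut19,Hut20}. The problem is to decide whether $p_{2\to2}=p_u$, that is, whether the $L^2$ theory covers the whole non-uniqueness phase.

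This fails for the $(q+1)$-regular tree $T$, where $p_{2\to2}=q^{-1/2}$ and $p_u=1$. The first nonamenable graphs with equality were found by Hutchcroft and Pan \cite{HP24}, following work of Grimmett and Newman \cite{GN90} and Schonmann \cite{Sch99} on $T\times\Z$. They are products of a tree with an infinite amenable Cayley graph, and the lamplighter graph over a tree. To our knowledge the problem was open for $T\times T$ and for every irreducible building of dimension at least two.

We solve it for all these graphs. The Hecke algebra of $(G,K)$ acts on a Hilbert space of functions of the clusters, and we denote its joint spectrum by $\wt\sigma_p$ (see Section~\ref{sec:spectral}). Its joint spectrum on $\ell^2(G/K)$ is the tempered spectrum $\wt\sigma_{\mathrm{temp}}$.

\begin{main}\label{thmA}
Assume that $r\ge2$. For $p\in(0,1)$ the following are equivalent.
\begin{enumerate}
\item Almost surely the number of infinite clusters is not one.
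\item There is $C$ with $\tau_p(x_0,gx_0)\le Ce^{-\rho(\mu_+(g))}$ for all $g\in G$.
\item $\wt\sigma_p\subseteq\wt\sigma_{\mathrm{temp}}$.
\item $p\le p_{2\to2}$.
\end{enumerate}
In particular, $p_u=p_{2\to2}$.
\end{main}

Non-uniqueness at $p_u$ was proved by Lyons and Schramm for Kazhdan groups \cite{LS99} and by Peres for nonamenable products \cite{Per00}; see also \cite{GTD16}. Our second result determines the decay rate at this point.

\begin{main}\label{thmB}
Assume that $r\ge2$ and $p\le p_u$. There is a $W$-invariant seminorm $\eta_p$ on $\fa$ such that
\[
\tau_p(x_0,gx_0)=\exp\bigl(-(\rho+\eta_p)(\mu_+(g))+o(\|\mu_+(g)\|)\bigr)\qquad\text{as }g\to\infty.
\]
It is a norm if and only if $p<p_u$. If $m=1$, or if $\cX$ is a Cartesian power of a regular tree, then $\eta_{p_u}=0$.
\end{main}

For instance, on $T\times T$ we have $\tau_{p_u}(x,y)=q^{-(1/2+o(1))d(x,y)}$, where $d$ is the graph distance, whereas $\tau_p$ is bounded below for every $p>p_u$.

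Part of the argument survives without radial symmetry. This gives a result for groups such as $\mathrm{SL}_n(\Z)$, $n\ge3$, and irreducible lattices in $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\R)$.

\begin{main}\label{thmC}
Let $\Gamma$ be an irreducible lattice in a connected semisimple Lie group $G$ with finite center, no compact factors and real rank at least $2$. Let $\Gamma_R$ be the set of elements moving the base point of $G/K$ by at most $R$. On the Cayley graph of $\Gamma$ for any finite generating set, there is no unique infinite cluster at $p_u$. Moreover, for $p\le p_u$ and $\varepsilon>0$,
\[
\lim_{R\to\infty}\frac1{|\Gamma_R|}\Bigl|\bigl\{\gamma\in\Gamma_R\colon\tau_p(e,\gamma)>|\Gamma_R|^{-1/2+\varepsilon}\bigr\}\Bigr|=0 .
\]
\end{main}

For $\mathrm{SL}_n(\Z)$, quantitative property (T) \cite{Oh02} gives an exponent of order $1/n$ in place of $1/2$. The value $1/2$ is optimal in this generality (Remark~\ref{rem:sharp}).

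Our approach has parallels with Wolf's proof \cite{Wol26} of a theorem of Lutsko, Weich and Wolf \cite{LWW}. That theorem says that in higher rank, outside type $A_2$, a discrete subgroup is tempered if its limit cone avoids the walls of the Weyl chamber. Two ideas in \cite{Wol26} have counterparts here. The first is that the domain of convergence of the Poincar\'e series is convex, and that information on the walls alone can force $\rho$ to lie in it. The second is that such a bound locates the joint spectrum, one self-adjoint operator at a time, by resolvent decay and Stone's formula.

We borrow the second idea for the spectral statement in Theorem~\ref{thmA}, with a cluster in place of an orbit. No hypothesis on the walls is available here, and the main step is to produce one. Let $\xi(v)$ be the decay rate of $\tau_p$ in direction $v\in\fa$, and let $s_\alpha$ be a simple reflection. If there is no unique infinite cluster, we prove that
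\begin{equation}\label{eq:wall}
\xi\Bigl(\frac{v+s_\alpha v}2\Bigr)\le\xi(v)-\rho\Bigl(\frac{v-s_\alpha v}2\Bigr)\qquad\text{whenever }\alpha(v)\ge0 .
\end{equation}
The reason is that a path between two points of a wall can make a detour through any of the exponentially many half-apartments bounded by that wall. This is a tilted form of the backscattering arguments used on trees and in the hyperbolic plane \cite{GN90,LaS97,Sch99,HP24}. Inequality~\eqref{eq:wall} says that the tangent forms of $\rho-\xi$ are antidominant. The shifted domain of convergence then contains the convex hulls of their Weyl orbits, and hence contains $0$ (Theorem~\ref{thm:convex}).

\begin{remark}
\begin{enumerate}
\item Buildings of type $\wt A_2$ are not an exception in Theorem~\ref{thmA}.
\item For a general product we only show that $\eta_{p_u}$ vanishes on at least one factor.
\item Theorem~\ref{thmC} concerns typical elements. We do not prove $p_u=p_{2\to2}$ for Cayley graphs of lattices.
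\end{enumerate}
\end{remark}

\section{Root groups and the decay rate}\label{sec:prelim}

\subsection{Notation for the groups}
We treat two settings at once, always with $r\ge2$.
\begin{enumerate}[label=(\Roman*)]
\item $G$ and $\cX$ are as in Theorem~\ref{thmA}, and we put $\Gamma=G$.
\item $G$ and $\Gamma$ are as in Theorem~\ref{thmC}, $\cX$ is a Cayley graph of $\Gamma$, and $X=G/K$ is the symmetric space with base point $o$.
\end{enumerate}
Let $Y=\Gamma\backslash G$ with its invariant probability measure $dg$. In setting (I) this is a single point. Put $d(g,h)=d_X(go,ho)$. Let $\Pi$ be the set of simple roots and $\fa_{++}$ the interior of $\fa_+$. We use the following structure theory \cite{BT72,Hel78}.

\begin{enumerate}[label=(G\arabic*)]
\item There are a $W$-invariant lattice $L\subseteq\fa$ and a homomorphism $v\mapsto a_v$ from $L$ to $G$ with $d(e,a_v)=\|v\|$. Every $w\in W$ has a representative $\dot w\in G$ with $\dot wa_v\dot w^{-1}=a_{wv}$. Every $g\in G$ can be written as $c_1a_vc_2$, where $c_1,c_2$ lie in a fixed compact set and $v\in L_+\coloneqq L\cap\fa_+$ is at bounded distance from $\mu_+(g)$.
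\item For $\alpha\in\Pi$ let $\rho_\alpha=\frac12(\rho-s_\alpha\rho)$, a positive multiple of $\alpha$. There is a closed subgroup $U_\alpha$ normalized by all $a_v$. The map $u\mapsto a_vua_v^{-1}$ multiplies Haar measure on $U_\alpha$ by $e^{-2\rho_\alpha(v)}$, and it is the identity if $\alpha(v)=0$.
\item For $u,u'\in U_\alpha$ and $v,v'\in L$ one has $d(ua_v,u'a_{v'})\ge\|v-v'\|$.
\end{enumerate}

Here $L$ is a lattice of cocharacters, and $U_\alpha$ is a root group of the rank one Levi subgroup attached to $\alpha$. Property (G3) holds because the Iwasawa projection is $1$-Lipschitz. For a tree factor, $L=\Z$ and $a_1$ is the product of two involutions reflecting a line in adjacent vertices. In that case $U_\alpha$ consists of the automorphisms fixing pointwise some ray to the repelling end of $a_1$.

A ball of radius $t$ in $G$ is covered by exponentially many translates of a compact set. Hence there is $C_0$ with
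\begin{equation}\label{eq:volU}
\vol\{u\in U_\alpha\colon d(e,u)\le t\}\le C_0e^{C_0t}.
\end{equation}

Let $\Xi$ be the Harish-Chandra function of $G$. For some $C$ and $N$,
\begin{equation}\label{eq:Xi}
\Xi(g)\le C(1+\|\mu_+(g)\|)^Ne^{-\rho(\mu_+(g))}.
\end{equation}
Convolution on $L^2(G)$ by a bi-$K$-invariant function $f\ge0$ has norm
\begin{equation}\label{eq:Herz}
\|f\|_{2\to2}=\int_Gf\,\Xi .
\end{equation}
See \cite{Cow97,FTN91,Mac71,Wal03} for these two facts.

Next we compare $\cX$ with $X$. There is a $\Gamma$-equivariant quasi-isometric embedding $\iota$ of the vertex set of $\cX$ into $X$. In setting (I), send each of finitely many orbit representatives to a point fixed by its stabilizer. In setting (II), take $\iota(\gamma)=\gamma o$ and use \cite{LMR00}.

We also fix a $\Gamma$-equivariant Borel map $x$ from $G$ to the vertex set. In (I) we put $x(g)=gx_0$. In (II) we choose $x(g)\in\Gamma$ so that $x(g)o$ is a closest orbit point to $go$. The function $\Delta(g)=d_X(go,\iota(x(g)))$ is continuous and integrable on $Y$; for non-uniform lattices see \cite[\S2]{Sha00}. We have
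\begin{equation}\label{eq:qi}
d_\cX(x(g),x(h))\le C\bigl(1+\Delta(g)+d(g,h)+\Delta(h)\bigr).
\end{equation}

\subsection{Percolation and the space of clusters}
We need the following facts.
\begin{enumerate}[label=(P\arabic*)]
\item Increasing events are positively correlated (Harris' inequality). In particular $\tau_p(x,z)\ge\tau_p(x,y)\tau_p(y,z)$.
\item The function $p\mapsto\tau_p(x,y)$ is increasing and left continuous. For $\kappa\ge1$ one has $\tau_{p^\kappa}\le\tau_p^\kappa$ \cite[Thm.~2.38]{Gri99}.
\item The number of infinite clusters is almost surely a constant in $\{0,1,\infty\}$. It equals one if and only if $\inf_{x,y}\tau_p(x,y)>0$. See \cite[Thm.~4.1]{LS99}, and \cite{Tan19} for general quasi-transitive graphs.
\item On a Cayley graph, an invariant measurable property of clusters almost surely holds for all infinite clusters or for none \cite[Thm.~3.3]{LS99}.
\item The set of $p$ for which $T_p$ is bounded on $\ell^2(\cX)$ is open. This follows from the entrywise bound $T_{p+\varepsilon}\le\sum_{k\ge0}(\frac\varepsilon{1-p}T_pA)^kT_p$, where $A$ is the adjacency matrix \cite[\S2]{Hut19}.
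\end{enumerate}

Consider the set of pairs $(\omega,\mathcal C)$, where $\omega$ is a configuration and $\mathcal C$ is a cluster of $\omega$. Give it the measure obtained by integrating counting measure against the law $\PP$ of $\omega$. Let $\cH$ be its $L^2$-space and $\pi$ the natural unitary representation of $\Gamma$ on $\cH$. The indicator functions $e_x$ of the sets $\{x\in\mathcal C\}$ satisfy
\[
\pi(\gamma)e_x=e_{\gamma x},\qquad\langle e_x,e_y\rangle=\tau_p(x,y).
\]
This representation is used in \cite{LS99} to exploit property (T).

\subsection{The decay rate}
Put
\[
\ell(g,h)=-\log\tau_p(x(g),x(h)),\qquad\bar\ell(h)=\int_Y\ell(g,gh)\,dg .
\]
By (P1), $\ell$ is a $\Gamma$-invariant pseudometric on $G$. Hence $\bar\ell$ is subadditive and $\bar\ell(h^{-1})=\bar\ell(h)$. From $\tau_p(x,y)\ge p^{d_\cX(x,y)}$ and \eqref{eq:qi} we get
\begin{equation}\label{eq:lip}
\bar\ell(h)\le C\log(1/p)\,(1+d(e,h)).
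\end{equation}

\begin{lemma}\label{la:xi}
There is a $W$-invariant seminorm $\xi=\xi_p$ on $\fa$ with $\xi(v)\le\bar\ell(a_v)$ for $v\in L$ and
\[
\int_Y\bigl|\ell(g,gh)-\xi(\mu_+(h))\bigr|\,dg=o(\|\mu_+(h)\|)\qquad\text{as }h\to\infty .
\]
\end{lemma}
\begin{proof}
For $v\in L$ let $\xi(v)=\lim_n\bar\ell(a_{nv})/n=\inf_n\bar\ell(a_{nv})/n$. This function is even, subadditive and homogeneous, and it is $W$-invariant by (G1). By \eqref{eq:lip} it extends to a seminorm on $\fa$.

For $v\ne0$ the element $a_v$ acts ergodically on $Y$, by Moore's theorem in setting (II). Kingman's subadditive ergodic theorem therefore gives $\ell(g,ga_{nv})/n\to\xi(v)$ in $L^1(Y)$.

Given $\varepsilon>0$, choose a finite subset of $L$ such that every large $H\in\fa$ lies within $\varepsilon\|H\|$ of a multiple $nv$ of one of its elements. Apply this to $H=\mu_+(h)$. By (G1) we have $h=c_1a_{nv}h'$ with $c_1$ bounded and $d(e,h')\le\varepsilon\|H\|+C$. The triangle inequality and \eqref{eq:lip} bound the integral in the statement by $C\varepsilon\|H\|+o(\|H\|)$.
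\end{proof}

We call a subset $Q\subseteq G$ \emph{tight} if the functions $g\mapsto\ell(g,gh)$, $h\in Q$, are uniformly bounded in measure on $Y$. In setting (I) this just means $\inf_{h\in Q}\tau_p(x_0,hx_0)>0$. Compact sets are tight by \eqref{eq:lip}. Products and inverses of tight sets are tight. Consequently
\[
L_0\coloneqq\{v\in L\colon\{a_{nv}\}_{n\in\Z}\text{ is tight}\}
\]
is a $W$-invariant subgroup of $L$, and $kv\in L_0$ with $k\ge1$ and $v\in L$ implies $v\in L_0$. By Lemma~\ref{la:xi}, $\xi$ vanishes on $L_0$.

\section{Reflecting open paths in a wall}\label{sec:wall}

In this section we prove \eqref{eq:wall}. The main estimate is a second moment computation with weights as in \cite{Lyo92}. On a first reading one may assume setting (I), where all conditions involving $Y$ are void.

\begin{proposition}\label{prop:reflect}
Let $\alpha\in\Pi$ and $v\in L$ with $\alpha(v)>0$, and put $b=v+s_\alpha v$.
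\begin{enumerate}
\item $\xi(b)\le2\max\bigl(0,\xi(v)-\rho_\alpha(v)\bigr)$.
\item If $\xi(v)<\rho_\alpha(v)$, then $b\in L_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $v_+=v$ and $v_-=-s_\alpha v$. Then
\[
\alpha(v_\pm)=\alpha(v),\qquad\xi(v_\pm)=\xi(v),\qquad b+v_-=v_+,\qquad\alpha(b)=0.
\]
Fix $\theta>\xi(v)$. After replacing $(v,\theta)$ by $(kv,k\theta)$ for a large $k$, we may assume $\bar\ell(a_{v_\pm})<\theta$.

\emph{Step 1: blocks.} For $l\in\N$ let $B_\pm(g)$ be the event that $x(g)$ and $x(ga_{v_\pm})$ are joined by an open path whose length exceeds their distance in $\cX$ by at most $l$. We call these events blocks. The support of a block is the set of edges lying on paths of the permitted length between its two endpoints.

Let $f_\pm(g)=-\log\PP(B_\pm(g))$. By \eqref{eq:qi} and dominated convergence we can fix $l$ with $\int_Yf_\pm<\theta$. Again by \eqref{eq:qi}, there are $r_\pm\in L^1(Y)$ such that $\iota$ maps all vertices of the support of $B_\pm(g)$ into the ball of radius $r_\pm(g)$ about $go$.

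Put $c_0=\alpha(v)/\|\alpha\|$, and fix $\varepsilon\in(0,c_0/2)$ and $\delta>0$. By Birkhoff's theorem there are $M>0$ and relatively compact sets $Y_\pm\subseteq Y$ of measure at least $1-\delta$ such that
\begin{equation}\label{eq:good}
\sum_{0\le j<i}f_\pm(ga_{jv_\pm})\le M+i\theta,\qquad r_\pm(ga_{iv_\pm})\le M+\varepsilon i
\end{equation}
for all $g\in Y_\pm$ and $i\ge0$. The constants $c,C$ below may depend on all these choices, but not on $n$ or $g$.

\emph{Step 2: a family of detours.} Fix a compact neighborhood $U_0$ of $e$ in $U_\alpha$ and normalize $\vol U_0=1$. For $n\ge1$ and $g\in G$ let
\[
S=S_n(g)=\{u\in U_0\colon gu\in Y_+,\ gua_{nb}\in Y_-\}.
\]
Then $\int_Y(1-\vol S_n(g))\,dg\le2\delta$. Hence $\vol S\ge1/2$ for all $g$ outside a subset of $Y$ of measure at most $4\delta$. Fix such a $g$.

The points $z_{+,i}=iv_+$ and $z_{-,i}=nb+iv_-$, $0\le i\le n$, form two segments in $\fa$. They start at $0$ and $nb$, and they meet for $i=n$. Note that $\alpha(z_{\pm,i})=i\alpha(v)$. For $u\in S$ define
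\[
E_u=\bigcap_{0\le i<n}B_+(gua_{z_{+,i}})\cap B_-(gua_{z_{-,i}}).
\]
We refer to the two blocks with index $i$ as the blocks of $u$ at height $i$. On $E_u$ the vertex $x(gu)$ is connected to $x(gua_{nb})$, which equals $x(ga_{nb}u)$ by (G2). The random variable
\[
Z=\int_S\frac{\mathbf 1_{E_u}}{\PP(E_u)}\,du
\]
is increasing, and $\EE Z\ge1/2$.

\emph{Step 3: the second moment.} For $u,u'\in S$ let $J=J(u,u')\in\{0,\dots,n\}$ be minimal such that the supports of the blocks of $u'$ at heights at least $J$ are disjoint from the supports of all blocks of $u$. Let $E'$ be the intersection of these blocks of $u'$. It is independent of $E_u$. By (P1) and \eqref{eq:good} we have $\PP(E_{u'})\ge e^{-2M-2J\theta}\PP(E')$. Therefore
\begin{equation}\label{eq:pair}
\PP(E_u\cap E_{u'})\le e^{2M+2J\theta}\,\PP(E_u)\PP(E_{u'}).
\end{equation}

Suppose that $J=j+1\ge1$. Then the support of a block of $u'$ at height $j$ meets the support of a block of $u$ at some height $i$. Let $z'\in\{z_{+,j},z_{-,j}\}$ and $z\in\{z_{+,i},z_{-,i}\}$ be the corresponding points, and put $t=d(ua_z,u'a_{z'})$. By (G3) and \eqref{eq:good},
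\[
c_0|i-j|\le\|z-z'\|\le t\le2M+\varepsilon(i+j).
\]
Since $\varepsilon<c_0/2$, it follows that $t\le2M+2\varepsilon j+t/2$, so $t\le4M+4\varepsilon j$. Thus
\[
d(e,a_{z'}^{-1}u^{-1}u'a_{z'})=d(ua_{z'},u'a_{z'})\le\|z-z'\|+t\le8M+8\varepsilon j .
\]
We have $\rho_\alpha(z')=j\rho_\alpha(v)$. So for every $u\in S$, (G2) and \eqref{eq:volU} give
\[
\vol\{u'\in S\colon J(u,u')=j+1\}\le Ce^{(8C_0\varepsilon-2\rho_\alpha(v))j}.
\]
Together with \eqref{eq:pair} this yields
\[
\EE Z^2\le C\Sigma_n,\qquad\Sigma_n\coloneqq\sum_{j=0}^ne^{(2\theta-2\rho_\alpha(v)+8C_0\varepsilon)j}.
\]
By the Cauchy--Schwarz inequality, $\PP(Z>0)\ge c/\Sigma_n$.

\emph{Step 4: the endpoints.} As $S$ is not empty, the images of $g$ and $ga_{nb}$ in $Y$ lie in the relatively compact set $(Y_+\cup Y_-)U_0^{-1}$. By \eqref{eq:qi}, the sets $x(gU_0)$ and $x(ga_{nb}U_0)$ lie in balls of bounded radius about $x(g)$ and $x(ga_{nb})$. If $Z>0$ and all edges in these two balls are open, then the two centers are connected. By (P1) we conclude that
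\begin{equation}\label{eq:lower}
\tau_p(x(g),x(ga_{nb}))\ge c/\Sigma_n
\end{equation}
for every $n$ and all $g$ outside a set of measure at most $4\delta$.

Take $\delta=1/8$ and let $n\to\infty$. Lemma~\ref{la:xi} gives
\[
\xi(b)\le\max\bigl(0,2\theta-2\rho_\alpha(v)+8C_0\varepsilon\bigr).
\]
Let $\varepsilon\to0$, undo the scaling by $k$, and let $\theta\downarrow\xi(v)$. This proves (i).

Under the assumption of (ii) we choose $\theta<\rho_\alpha(v)$, and then $\varepsilon$ so small that $\Sigma_n$ is bounded. Since $\delta$ is arbitrary, \eqref{eq:lower} shows that $kb\in L_0$ for the original $b$. Hence $b\in L_0$.
\end{proof}

The second part of the proposition also shows that tightness spreads from one direction to all directions.

\begin{lemma}\label{la:unique}
If $L_0\ne\{0\}$, then almost surely there is a unique infinite cluster.
\end{lemma}
\begin{proof}
Choose $v_0\in L_0$ and $\alpha\in\Pi$ with $\alpha(v_0)>0$. The vector $y=v_0-s_\alpha v_0$ lies in $L_0$, and it satisfies $s_\alpha y=-y$, $\rho_\alpha(y)>0$ and $\xi(y)=0$. Let $v\in L$ be arbitrary. For large $k$,
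\[
\xi(v+ky)\le\xi(v)<\rho_\alpha(v+ky).
\]
Proposition~\ref{prop:reflect}(ii), applied to $v+ky$, gives $v+s_\alpha v\in L_0$. The vector $v-s_\alpha v$ is a rational multiple of $y$, so it also lies in $L_0$. Hence $2v\in L_0$, and $L_0=L$.

Using a basis of $L$ and (G1), we can now write $G$ as a finite product of tight sets. So $G$ is tight, and there is $c>0$ with
\begin{equation}\label{eq:lro}
\int_Y\tau_p(x(g),x(gh))\,dg\ge c\qquad\text{for all }h\in G.
\end{equation}
In setting (I) this gives $\inf\tau_p>0$, and we conclude by (P3).

In setting (II), the left side of \eqref{eq:lro} is the matrix coefficient of the unit vector $g\mapsto e_{x(g)}$ in $\operatorname{Ind}_\Gamma^G\cH$. The element of least norm in the closed convex hull of its orbit is $G$-invariant, and it is nonzero by \eqref{eq:lro}. Thus $\cH$ contains a $\Gamma$-invariant vector $\phi\ne0$.

For small $t>0$ the invariant set $\{|\phi|>t\}$ has finite positive measure. It selects finitely many clusters in almost every configuration, and at least one with positive probability. The selected clusters are infinite, because an invariant random finite subset of $\Gamma$ is empty. By (P4), with positive probability the number of infinite clusters is finite and nonzero. By (P3) it is one.
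\end{proof}

\begin{proposition}\label{prop:wall}
If there is no unique infinite cluster, then \eqref{eq:wall} holds for all $\alpha\in\Pi$ and all $v\in\fa$ with $\alpha(v)\ge0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{la:unique}, $L_0=\{0\}$. Let $v\in L$ satisfy $\alpha(v)>0$ and $v+s_\alpha v\ne0$. Proposition~\ref{prop:reflect}(ii) forces $\xi(v)\ge\rho_\alpha(v)$. Since $\rho_\alpha(v)=\rho(\frac{v-s_\alpha v}2)$, Proposition~\ref{prop:reflect}(i) is then exactly \eqref{eq:wall}. Because $r\ge2$, the positive multiples of such $v$ are dense in the half-space $\{\alpha\ge0\}$. The claim follows by homogeneity and continuity.
\end{proof}

\section{Spectral theory on the space of clusters}\label{sec:spectral}

In this section we work in setting (I) and normalize $\vol K=1$. The Hecke algebra $\mathcal A=C_c(K\backslash G/K)$ is a commutative $*$-algebra with unit $\mathbf 1_K$. It acts on the space $\cH^K$ of $K$-fixed vectors through $\pi$, and on $\ell^2(G/K)$ by right convolution. We write $\sigma(\pi(D))$ and $\sigma(D)$ for the two spectra of $D\in\mathcal A$.

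As in \cite[\S4.2]{Wol26}, we describe the joint spectrum through individual operators:
\[
\wt\sigma_p=\{\chi\in\operatorname{Hom}(\mathcal A,\C)\colon\chi(D)\in\sigma(\pi(D))\text{ for all }D=D^*\in\mathcal A\}.
\]
This is the Gelfand spectrum of the norm closure of $\pi(\mathcal A)$. The set $\wt\sigma_{\mathrm{temp}}$ is defined in the same way with $\sigma(D)$.

The next proof is the resolvent argument of \cite[\S4.1]{Wol26}, with the sum over an orbit replaced by the expected sum over a cluster. The statement can also be derived from \cite{CHH88}.

\begin{proposition}\label{prop:stone}
Suppose that $\tau_p(x_0,gx_0)\le Ce^{-\rho(\mu_+(g))}$ for all $g\in G$. Then $\sigma(\pi(D))\subseteq\sigma(D)$ for every self-adjoint $D\in\mathcal A$. Hence $\wt\sigma_p\subseteq\wt\sigma_{\mathrm{temp}}$.
\end{proposition}
\begin{proof}
For $z\notin\sigma(D)$ let $k_z=(D-z)^{-1}\mathbf 1_K$ be the resolvent kernel. Since $D$ has finite range, conjugation by the weight $e^{\varepsilon\min(d(e,\cdot),n)}$ changes $D$ by $O(\varepsilon)$ in operator norm, uniformly in $n$. So for $z$ in a compact subset of $\C\setminus\sigma(D)$ and small $\varepsilon>0$, the functions $e^{\varepsilon d(e,\cdot)}k_z$ are uniformly bounded in $L^2(G)$.

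Let $f\in\cH^K$ satisfy $|f|\le C\sum_{x\in O}e_x$ for a finite set $O$ of vertices. Such vectors are dense in $\cH^K$. By (P1) and the assumption, the coefficient $F(g)=\langle\pi(g)f,f\rangle$ is $O(e^{-\rho(\mu_+(g))})$. Thus $e^{-\varepsilon d(e,\cdot)}F\in L^2(G)$ for every $\varepsilon>0$. It follows that
\[
z\longmapsto\int_Gk_z(g)F(g)\,dg
\]
is holomorphic on $\C\setminus\sigma(D)$.

For $|z|>\|D\|_{L^1}$ the Neumann series shows that this function equals $\langle(\pi(D)-z)^{-1}f,f\rangle$. The equality extends to $\C\setminus\R$. By Stone's formula, the spectral measure of $f$ vanishes on $\R\setminus\sigma(D)$. The claim follows by density.
\end{proof}

\begin{lemma}\label{la:norm}
\begin{enumerate}
\item If $\tau_p(x_0,gx_0)\le Ce^{-\rho(\mu_+(g))-\varepsilon\|\mu_+(g)\|}$ for some $\varepsilon>0$ and all $g$, then $T_p$ is bounded on $\ell^2(\cX)$.
\item If $\wt\sigma_p\subseteq\wt\sigma_{\mathrm{temp}}$, then $p\le p_{2\to2}$.
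\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x_1,\dots,x_k$ represent the orbits of vertices. Then $\ell^2(\cX)$ embeds into $L^2(G)^k$, and up to constant factors $T_p$ is given by the kernels $(g,h)\mapsto\tau_p(x_i,g^{-1}hx_j)$. By (P1), each of them is dominated by the convolution kernel of a multiple of $e^{-\rho\circ\mu_+-\varepsilon\|\mu_+\|}$. This convolution is bounded by \eqref{eq:Xi} and \eqref{eq:Herz}.

(ii) By Gelfand theory, $\|\pi(D)\|\le\|D\|_{2\to2}$ for all $D\in\mathcal A$. Take $f=\sum_{x\in Kx_0}e_x$ and $D=\mathbf 1_{KgK}/\vol(KgK)$. Then \eqref{eq:Herz} gives
\[
\tau_p(x_0,gx_0)\le\langle\pi(D)f,f\rangle\le\|f\|^2\,\Xi(g).
\]
By (P2) and \eqref{eq:Xi}, part (i) applies to $p^\kappa$ for every $\kappa>1$.
\end{proof}

\section{The Poincar\'e series of a cluster}\label{sec:poincare}

\subsection{The domain of convergence}
In setting (I), the expected Poincar\'e series of the cluster of $x_0$ is
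\[
P_\lambda=\int_G\tau_p(x_0,gx_0)\,e^{-\lambda(\mu_+(g))}\,dg,\qquad\lambda\in\fa^*.
\]
By Lemma~\ref{la:xi}, the closure of $\{\lambda\colon P_{\lambda+\rho}<\infty\}$ is the convex set
\[
\cR\coloneqq\{\lambda\in\fa^*\colon\lambda\ge\rho-\xi\text{ on }\fa_+\}.
\]
It plays the role of the set $R'$ in \cite[\S5]{Wol26}. In setting (II) we take this formula as the definition of $\cR$. Let $\eta=\eta_p$ be the $W$-invariant function on $\fa$ that equals $\xi-\rho$ on $\fa_+$.

\begin{theorem}\label{thm:convex}
In either setting, suppose that there is no unique infinite cluster. Then $0\in\cR$ and $\eta$ is a seminorm. In particular,
\begin{equation}\label{eq:sharp}
\bar\ell(a_v)\ge\xi(v)\ge\rho(v)\qquad\text{for all }v\in L_+.
\end{equation}
\end{theorem}
\begin{proof}
Let $v\in\fa_{++}$. Since $\xi$ is a seminorm, there is a linear form $\varphi\le\xi$ with $\varphi(v)=\xi(v)$. Then $\lambda=\rho-\varphi$ lies in $\cR$ and satisfies $\lambda(v)=-\eta(v)$. For $\alpha\in\Pi$, Proposition~\ref{prop:wall} gives
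\[
\varphi\Bigl(\frac{v+s_\alpha v}2\Bigr)\le\xi\Bigl(\frac{v+s_\alpha v}2\Bigr)\le\varphi(v)-\rho\Bigl(\frac{v-s_\alpha v}2\Bigr),
\]
that is, $\lambda(v-s_\alpha v)\le0$. The vector $v-s_\alpha v$ is a positive multiple of the coroot of $\alpha$. Hence $\lambda$ is antidominant, and so $w\lambda\ge\lambda$ on $\fa_+$ for every $w\in W$. We obtain
\[
0\in\conv(W\lambda)\subseteq\cR,
\]
which proves \eqref{eq:sharp}.

The inclusion $W\lambda\subseteq\cR$ says that $-\lambda\le\eta$ on all of $\fa$, and equality holds at $v$. By $W$-invariance, $\eta$ therefore agrees at every regular vector with the supremum of the linear forms below it. Both functions are continuous, so they agree everywhere, and $\eta$ is sublinear. Finally, $\eta$ is even, because $\xi$ is even and $\rho$ is fixed by the opposition involution.
\end{proof}

\subsection{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}
We begin with an observation that holds in both settings.

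\begin{lemma}\label{la:atpu}
We have $0<p_u<1$. For $p\le p_u$ there is no unique infinite cluster, and \eqref{eq:sharp} holds.
\end{lemma}
\begin{proof}
Since $\cX$ has bounded degree, $p_u>0$. For $p<p_u$, Theorem~\ref{thm:convex} gives $\bar\ell(a_v)\ge\rho(v)$ on $L_+$. By \eqref{eq:lip} this fails for $p$ close to $1$, so $p_u<1$. By left continuity and dominated convergence, the inequality persists at $p=p_u$. Hence $\inf\tau_{p_u}=0$, and uniqueness fails at $p_u$ by (P3). So Theorem~\ref{thm:convex} applies at $p_u$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
In setting (I), \eqref{eq:sharp} reads
\begin{equation}\label{eq:pointwise}
\tau_p(x_0,a_vx_0)\le e^{-\rho(v)},\qquad v\in L_+.
\end{equation}
With (G1) and (P1) this shows that (i) implies (ii). Proposition~\ref{prop:stone} shows that (ii) implies (iii), and Lemma~\ref{la:norm}(ii) shows that (iii) implies (iv).

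If $T_p$ is bounded, then $\tau_p(x_0,\cdot)$ is square summable, so uniqueness fails by (P3). Thus $p_{2\to2}\le p_u$, and (iv) implies (i) by Lemma~\ref{la:atpu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The asymptotic formula is Lemma~\ref{la:xi}. By Lemma~\ref{la:atpu} and Theorem~\ref{thm:convex}, $\eta_p$ is a seminorm. If $p=p_u^\kappa$ with $\kappa>1$, then (P2) gives $\xi_p\ge\kappa\xi_{p_u}\ge\kappa\rho$ on $\fa_+$. So $\eta_p$ is a norm.

Suppose that $\eta_{p_u}$ were a norm. Then $T_{p_u}$ would be bounded by Lemma~\ref{la:norm}(i), and (P5) would give $p_{2\to2}>p_u$. This is impossible. Hence $\{\eta_{p_u}=0\}$ is a nonzero $W$-invariant subspace of $\fa$.

The summands of $\fa=\fa_1\oplus\dots\oplus\fa_m$ belonging to the factors of $G$ are irreducible and pairwise inequivalent $W$-modules. So $\eta_{p_u}$ vanishes on at least one of them, which settles the case $m=1$. On a Cartesian power of a regular tree, $\eta_{p_u}$ is invariant under permutations of the factors, so it vanishes on all of them.
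\end{proof}

\begin{example}
Let $\cX$ be the $1$-skeleton of the building of $\mathrm{SL}_n$, $n\ge3$, over a local field with residue field of size $q$. Then
\[
2^{-n}\le q^{\lfloor n^2/4\rfloor/2}\,p_u\le1 .
\]
For the upper bound, let $v$ be $n$ times the $j$-th fundamental coweight. Then $a_v$ moves $o$ along $n$ edges, and \eqref{eq:pointwise} gives $p_u^n\le q^{-nj(n-j)/2}$. For the lower bound, use $T_p\le\sum_kp^kA^k$ and the formula $\|A\|=\sum_{j=1}^{n-1}\binom njq^{j(n-j)/2}$ given by the Satake transform.
\end{example}

\subsection{Typical elements of a lattice}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The first assertion is contained in Lemma~\ref{la:atpu}. Let $p\le p_u$ and put $G_R=\{h\in G\colon d(e,h)\le R\}$. We have $\vol G_{R+1}\asymp\vol G_R$, and by \cite{EM93}
\begin{equation}\label{eq:count}
|\Gamma_R|\asymp\vol G_R=e^{(2\|\rho\|+o(1))R}.
\end{equation}

Fix a small $\varepsilon>0$. The set of $h\in G_R$ with $\rho(\mu_+(h))<(\|\rho\|-\varepsilon)R$ has volume at most $e^{(2\|\rho\|-2\varepsilon+o(1))R}$. For all other $h\in G_R$, Theorem~\ref{thm:convex} gives $\xi(\mu_+(h))\ge(\|\rho\|-\varepsilon)R$. By Lemma~\ref{la:xi} and Markov's inequality, the set
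\[
\mathcal B_R=\{(g,h)\in Y\times G_R\colon\ell(g,gh)<(\|\rho\|-2\varepsilon)R\}
\]
has measure $o(\vol G_R)$.

The set $\{g\in G\colon x(g)=e\}$ is a fundamental domain for $\Gamma$. Choose a subset $F$ of it of positive measure that is contained in some $G_c$. Suppose that $\gamma\in\Gamma_R$ satisfies
\[
\tau_p(e,\gamma)>e^{-(\|\rho\|-2\varepsilon)R}.
\]
Then all pairs $(g,h)$ with $g\in F$ and $gh\in\gamma F$ belong to $\mathcal B_{R+2c}$. These sets of pairs are disjoint for distinct $\gamma$, and they all have the same positive measure. So the number of such $\gamma$ is $o(\vol G_R)$. As $\varepsilon$ is arbitrary, the theorem follows from \eqref{eq:count}.
\end{proof}

\begin{remark}\label{rem:sharp}
The exponent $1/2$ cannot be increased uniformly in the generating set. Let $\Gamma$ be cocompact and take $\Gamma_t\setminus\{e\}$ as generating set, with $t$ large. Comparison with convolution by $\mathbf 1_{G_{t+c}}$, using \eqref{eq:Xi} and \eqref{eq:Herz}, gives $\|A\|\le e^{(\|\rho\|+o(1))t}$. Hence $p_u\ge e^{-(\|\rho\|+o(1))t}$. Every $\gamma\in\Gamma_R$ has word length at most $C+R/(t-c)$. Given $\varepsilon>0$, we can thus fix $t$ so that $\tau_{p_u}(e,\gamma)\ge|\Gamma_R|^{-1/2-\varepsilon}$ for all large $R$ and all $\gamma\in\Gamma_R$.
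\end{remark}

\end{document}
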